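# Near-optimal couplings for the jackknife multiplier bootstrap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Kato proved that the jackknife multiplier bootstrap (JMB) for the supremum of a $U$-process has coupling error about $n^{-1/4}$ and Kolmogorov error about $n^{-1/16}$. For bounded VC type classes we improve both to $n^{-1/2}$ up to logarithms, which is optimal. No condition is imposed on correlations or on increments. The coupling has exponential tails and needs no lower bound on variances. Unbounded kernels are also covered. The proof combines a martingale argument for bootstrap quantiles with a new inequality for Gaussian polyhedra.

## 1. Results

### Setting

Let $X_1,\dots,X_n$ be i.i.d. with law $P$, and let $n>r\ge1$. Let $\mathcal H$ be a countable class of symmetric measurable kernels of order $r$, with symmetric envelope $H$. Assume that $\mathcal H$ is VC type: for some $A\ge e$ and $v\ge 1$,
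$$\sup_\nu N(\mathcal H,L^2(\nu),\epsilon\|H\|_{L^2(\nu)})\le(A/\epsilon)^v\qquad(0<\epsilon\le1),$$
where $\nu$ ranges over finitely supported probability measures. Put $K=v\log(A\vee n)$. Write $h_k=P^{r-k}h$, and assume that each $H_k=P^{r-k}H$ is finite.

Let $I_{n,k}$ be the set of $k$-tuples of distinct indices, and let $U_n(h)$ be the $U$-statistic with kernel $h$. Put $\mathbb U_n(h)=\sqrt n\{U_n(h)-P^rh\}$. With standard normal $\xi_i$, independent of each other and of the data $X$, the JMB process is
$$\mathbb U_n^\sharp(h)=\frac1{\sqrt n}\sum_{i=1}^n\xi_i\Big[\frac1{|I_{n-1,r-1}|}\sum_{(i,i_2,\dots,i_r)\in I_{n,r}}h(X_i,X_{i_2},\dots,X_{i_r})-U_n(h)\Big].$$
Let $W_P$ be the $P$-Brownian bridge. For any drift $\mu:\mathcal H\to\mathbb R$ that is bounded above, set
$$Z=\sup_h\{\mathbb U_n(h)/r+\mu(h)\},\quad Z^\sharp=\sup_h\{\mathbb U_n^\sharp(h)+\mu(h)\},\quad \tilde Z=\sup_h\{W_P(h_1)+\mu(h)\}.$$
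Chen and Kato [1] take $\mu=0$ and a pointwise measurable class, which reduces to a countable one.

We use quantile couplings. Apply the quantile function of $\tilde Z$ to the randomized probability integral transform of $Z$, and call the result $\tilde Z_n$. Define $\tilde Z_n^\sharp$ in the same way from $Z^\sharp$ and its conditional law given $X$. Both variables have the law of $\tilde Z$, and $\tilde Z_n^\sharp$ is independent of $X$. We write $d_K$ for Kolmogorov distance.

### Previous results

Theorem 3.1 of [1] uses parameters $q\in[4,\infty]$, $b_{\mathfrak g}\ge\|H_1\|_q$, $b_{\mathfrak h}\ge\|H_2\|_q$, $\bar\sigma_{\mathfrak g}\ge\sup\|h_1\|_2$, $\sigma_{\mathfrak h}\ge\sup\|h_2\|_2$ and $\chi_n=\sum_{k=3}^rn^{-(k-1)/2}K^{k/2}\|H_k\|_2$. Under further moment and growth conditions it gives a bootstrap coupling with failure probability $O(\beta+1/n)$ and error of order
$$\beta^{-3/2}\Big[\frac{\{(b_{\mathfrak g}\vee\sigma_{\mathfrak h})\bar\sigma_{\mathfrak g}K^{3/2}\}^{1/2}}{n^{1/4}}+\frac{b_{\mathfrak g}K}{n^{1/2-1/q}}+\text{four further terms}\Big].\tag{1}$$
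For a fixed class, the resulting Kolmogorov bound is about $n^{-1/16}$.

The strongest later results I know concern sums in $\mathbb R^d$ with variances bounded below.

* With unrestricted covariance, the bootstrap rate is $(\log^5(dn)/n)^{1/4}$ [2]. Rates near $n^{-1/2}$ hold under a lower eigenvalue bound [3].
* After the $n^{-1/3}$ bound of Gao and Zhang [4], *Gaussian approximation* at a rate near $n^{-1/2}$ with unrestricted covariance was proved by Lopes and Masini [5] and by Chernozhukov, Chetverikov, Kato and Koike [6]. For independent centered vectors with unit coordinate variances and entries bounded by $B$, [6, Corollary 1] bounds the error over rectangles by
$$CBn^{-1/2}\log^{3/2}(ed)\log^{1/2}(en).\tag{2}$$
* The *bootstrap* bound near $n^{-1/2}$ in [5, Theorem 2.3] is uniform over rectangles, but assumes $\|X_{1j}\pm X_{1k}\|_{\psi_2}\le B\|X_{1j}\pm X_{1k}\|_2$. For fine discretizations of indicator classes this forces $B$ to be large.
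* For bounded coordinates and arbitrary correlation, Chernozhukov and Chetverikov [7] prove relative size validity of level-$\alpha$ bootstrap tests when $\log(dn/\alpha)=o(n^{1/5})$.

### New results

Fix $p\ge2$ with $L:=K+p\le n$ and $H\in L^p(P^r)$. Let $X_i^j$ be independent with law $P$. For $0\le l\le k$ define
$$s_{k,l}(x_1,\dots,x_l)=\sup_h\|h_k(x_1,\dots,x_l,\cdot)\|_{L^2(P^{k-l})},\qquad m_{k,l}=\Big\|\max_{i_1,\dots,i_l\le n}s_{k,l}(X^1_{i_1},\dots,X^l_{i_l})\Big\|_p.$$
Then $m_{k,l}\le n^{l/q}\|s_{k,l}\|_q\le n^{l/q}\|H_k\|_q$ for $q\ge p$. Set
$$\omega_k=\min\Big\{\sum_{l=0}^k(L/n)^{l/2}m_{k,l},\ \|H_k\|_p\Big\},$$
$$\Delta_p=\frac{L\log n}{\sqrt n}\,m_{1,1}+\sqrt n\sum_{k=2}^r(L/n)^{k/2}\omega_k+n^{-r}\|H\|_p.$$

**Theorem 1.** The following hold with $C$ depending only on $r$.

(a) $\mathbb E|Z-\tilde Z_n|+\mathbb E|Z^\sharp-\tilde Z_n^\sharp|\le C\Delta_p$.

(b) $\|Z-\tilde Z_n\|_p+\|Z^\sharp-\tilde Z_n^\sharp\|_p\le C\Delta_p+CKL\,m_{1,1}n^{-1/2}\log n$.

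(c) Suppose $\operatorname{Var}_P(h_1)\ge\underline\sigma^2>0$ for all $h$, and put $\delta_p=\sqrt K\Delta_p/\underline\sigma$. For $\beta\in(0,1)$, with probability at least $1-\beta$,
$$d_K(\mathcal L(Z^\sharp\mid X),\tilde Z)\le C(\beta^{-1/p}\delta_p)^{p/(p+1)}.$$
Also $d_K(Z,\tilde Z)\le C\delta_p^{p/(p+1)}$.

(d) If moreover $p\ge\log n$, both distances in (c) are at most $C\delta_p$ with probability at least $1-e^{-p}$. The conditional $\alpha$-quantile $c^\sharp_\alpha$ of $Z^\sharp$ satisfies $\sup_\alpha|\mathbb P(Z\le c_\alpha^\sharp)-\alpha|\le C\delta_p$.

If $H\le1$, then $\Delta_p\le CLn^{-1/2}\log n$. For a fixed bounded class and $\beta\ge e^{-n/2}$, Markov's inequality gives the following comparison.

| | [1], omitting logarithms | Theorem 1 |
|---|---|---|
| Coupling error at failure probability $\beta$ | $\beta^{-3/2}n^{-1/4}$ | $n^{-1/2}\log^2n\cdot\min\{1/\beta,\log(n/\beta)\}$ |
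| Bootstrap Kolmogorov error | $n^{-1/16}$ | $n^{-1/2}\log^{5/2}n$ |
| Failure probability of that bound | $n^{-1/16}$ | $n^{-c}$, for any fixed $c$ |

In the parameters of [1], part (a) with $p=2$ replaces (1) by
$$\beta^{-1}\Big[\frac{b_{\mathfrak g}K\log n}{n^{1/2-1/q}}+\frac{\sigma_{\mathfrak h}K}{\sqrt n}+\frac{b_{\mathfrak h}K^2}{n^{1-1/q}}+\chi_n\Big].$$
The only growth condition is $K+2\le n$. For a fixed class this improves the power of $n$ whenever $q>4$.

The core of the proof is the following theorem on maxima, which to my knowledge is also new.

**Theorem 2.** Let $n\ge2$, and let $x_1,\dots,x_n\in\mathbb R^d$ be i.i.d. and centered, with covariance $\Gamma$ and $\|x_i\|_\infty\le b$. For $\mu\in\mathbb R^d$, let $M$, $M^\sharp$ and $\tilde M$ be the largest coordinates of
$$\mu+\sum_ix_i,\qquad \mu+\sum_i\xi_ix_i,\qquad \mu+N(0,n\Gamma).$$
Let $G$ be either the distribution function of $M$ or the conditional distribution function of $M^\sharp$ given $(x_i)$. Let $\tilde G$ be that of $\tilde M$, and put $\ell=\log(2dn)$. The following hold with an absolute constant $C$.

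(a) $\mathbb E\int|G-\tilde G|\le Cb\,\ell\log n$.

(b) For $u\in(0,1)$, $\bar u=u\wedge(1-u)$ and $p\ge1$,
$$\|G^{-1}(u)-\tilde G^{-1}(u)\|_p\le Cb\{\log(2d)\log(dn/\bar u)\log n+p\}.$$

(c) In the bootstrap case, if $n\Gamma_{jj}\ge\underline\sigma^2>0$ for all $j$, then for $t>0$, with probability at least $1-e^{-t}$,
$$\|G-\tilde G\|_\infty\le C(b/\underline\sigma)\sqrt{\log(2d)}\,(\ell\log n+t).$$

For bounded standardized observations $b\asymp n^{-1/2}$. Part (c) then gives the rate $n^{-1/2}\log^{3/2}(dn)\log n$ for the maximum, without the increment condition of [5]. Together with (2), it gives valid tests of fixed level when $\log d=o(n^{1/3}/\log^{2/3}n)$, for arbitrary correlation.

Section 6 gives lower bounds and an application to local $U$-processes. I do not claim that the logarithms, the extra factor $K$ in Theorem 1(b), or the heavy-tailed Kolmogorov rates are optimal. The bound (2) is used only for $d_K(Z,\tilde Z)$ and the resulting statements about test size.

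**Credit for methods.** Logistic smoothing with a small added Gaussian component appears in [6]. Log-concavity of facet functions, the "facet sensitivity" corresponding to $S$ below, and a variational treatment of its curvature appear in [5]. Such variational formulas go back to Helffer and Sjöstrand and to [8]. Lemma 4 adapts Nazarov's translation argument and is related to estimates in [4, 6]. Lemma 7 is a VC-class analogue of inequalities in [9, 10]. The main new ingredients are Lemma 3 and the martingale of quantiles in Section 4.

In Sections 2–4, all constants are absolute.

## 2. Gaussian polyhedra

Let $\gamma$ be standard Gaussian measure on $\mathbb R^m$, and let $\varphi$ be the $N(0,1)$ density. Define
$$I(\psi)=\int(m-|z|^2)\psi\,d\gamma,\qquad I(Q)=I(1_Q).$$

Suppose $0\le\psi\le1$ and $V=\int\psi\,d\gamma>0$. Let $\bar z$ be the mean of $\psi\,d\gamma/V$. Jensen's inequality gives $e^{|\bar z|^2}\le e^{|\bar z|^2/2}/V$, so
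$$|\bar z|^2\le2\log(1/V).\tag{3}$$
We also use the elementary inequality
$$V\log(1/V)\le V\log(1/\theta)+\theta\qquad(\theta>0).\tag{4}$$

De, Nadimpalli and Servedio [11] showed that $I(Q)=O(\log d)$ for an intersection of $d$ halfspaces containing the origin. We need a bound nearly proportional to the volume.

**Lemma 3.** If $Q$ is an intersection of $d$ halfspaces and $V=\gamma(Q)$, then
$$I(Q)\le144\log(2d)\,V\log(e/V).$$

*Proof.* Assume $V>0$ and write $Q=\{z:a_j\cdot z\le c_j,\ j\le d\}$. Put $\delta=1/(16\log(2d))$. Let $\Pi$ be Euclidean projection onto $(1-\delta)Q$, and let $u(z)=z-\Pi z$.

The map $u$ is Lipschitz and piecewise affine. Almost everywhere, its derivative is an orthogonal projection $P_z$. The range of $P_z$ contains $u(z)$ and is spanned by $k(z):=\operatorname{rank}P_z$ of the normals $a_j$.

For $z\in Q$ we have $(1-\delta)z\in(1-\delta)Q$. The projection inequality therefore gives $u\cdot(u-\delta z)\le0$. Since $u\cdot z\le|u||P_zz|$, it follows that
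$$|u|\le\delta|P_zz|,\qquad 0\le u\cdot z\le\delta|P_zz|^2\qquad(z\in Q).\tag{5}$$

On the $j$th facet of $Q$,
$$a_j\cdot(u-\delta z)=(1-\delta)c_j-a_j\cdot\Pi z\ge0.$$
The divergence theorem for the field $u-\delta z$ with Gaussian weight now yields
$$\delta I(Q)\le\int_Q(k-u\cdot z)\,d\gamma\le V\langle k\rangle,\tag{6}$$
where $\langle\cdot\rangle$ is the mean under $\gamma(\cdot\mid Q)$.

The map $z\mapsto z+u(z)=2z-\Pi z$ is injective, because $\Pi$ is 1-Lipschitz. Its Jacobian is $2^{k(z)}$. A change of variables and (5) give
$$\int_Q2^{k(z)}e^{-2\delta|P_zz|^2}d\gamma\le1.$$
Summing over the possible ranges of $P_z$ gives
$$\int(2d)^{-k(z)}e^{|P_zz|^2/4}d\gamma\le\sum_k\binom dk(2d)^{-k}2^{k/2}\le e.$$
By Jensen's inequality under $\gamma(\cdot\mid Q)$, these two bounds imply
$$\langle k\rangle\log2\le2\delta\langle|P_zz|^2\rangle+\log(1/V),\qquad\langle|P_zz|^2\rangle\le4\log(2d)\langle k\rangle+4\log(e/V).$$
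Hence $(\log2-\frac12)\langle k\rangle\le(1+8\delta)\log(e/V)$, and so $\langle k\rangle\le9\log(e/V)$. Insert this in (6). ∎

The next lemma is needed only for Theorem 2(c). Let the $a_j$ be unit vectors and let the $c_j$ be distinct. Put $t_j=c_j+y$ and
$$Q_y=\{z:a_j\cdot z\le t_j\ \forall j\},\qquad P_j(y)=\{z\in a_j^\perp:a_k\cdot z\le t_k-(a_k\cdot a_j)t_j\ \forall k\}.$$
Partition $\mathbb R^m$ according to the index maximizing $a_j\cdot z-c_j$. Fubini's theorem shows that $\gamma(Q_y)$ and $I(Q_y)$ are absolutely continuous in $y$, with respective derivatives
$$\varrho(y)=\sum_j\varrho_j(y),\qquad\iota(y)=\sum_j\{\varphi(t_j)I(P_j(y))+(1-t_j^2)\varrho_j(y)\}.$$
Here $\varrho_j(y)=\varphi(t_j)\gamma(P_j(y))$, and $\gamma$ and $I$ are computed within $a_j^\perp$.

**Lemma 4.** Let $\ell=\log(2dn)$ with $n\ge2$, and let $\epsilon=\ell^{-1/2}$. Let $\lambda$ be the equal mixture of $\delta_0$, $\delta_\epsilon$ and the uniform law on $[0,\epsilon]$. Then
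$$\iota(0)\le C\ell\Big(\int\varrho\,d\lambda+\frac1n\Big).$$

*Proof.* The divergence theorem gives $|I(Q_y)|\le\sum_j|t_j|\varrho_j$. Splitting the sums at $|t_j|=3\sqrt\ell$ gives
$$|I(Q_y)|\le C\sqrt\ell\,(\varrho+1/n),\qquad\sum_jt_j^2\varrho_j\le C\ell(\varrho+1/n).\tag{7}$$

A standard Gaussian conditioned on a convex set $R$ has covariance at most the identity, by the Brascamp–Lieb inequality. With $\theta=(2dn)^{-2}$, (3) and (4) therefore give $I(R)\ge-4\ell\gamma(R)-2\theta$.

For $y\ge0$ we have $P_j(0)\subset P_j(y)$, since $a_k\cdot a_j\le1$. The difference splits into at most $d$ convex sets, according to the first violated constraint. Thus
$$\max\{0,I(P_j(0))\}\le I(P_j(y))+4\ell\gamma(P_j(y))+2d\theta.$$

If $c_j\le3\sqrt\ell$ and $0\le y\le\epsilon$, then $\varphi(c_j)\le e^4\varphi(c_j+y)$. By Lemma 3, the other indices contribute at most $C/n$ to $\sum_j\varphi(c_j)I(P_j(0))$. Using (7), we obtain
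$$\iota(0)\le\varrho(0)+e^4\iota(y)+C\ell\{\varrho(y)+1/n\}.$$
Average over $y\in[0,\epsilon]$, and bound $\epsilon^{-1}\{I(Q_\epsilon)-I(Q_0)\}$ by (7). ∎

## 3. One replacement step

For a matrix $S$ write $S[x]=x^\top Sx$. Vectors in $\mathbb R^d$ are given an extra coordinate with index $0$ and value $0$. Define
$$\pi_k(v)=\frac{e^{v_k}}{\sum_{l=0}^de^{v_l}},\qquad f=\pi_0,\qquad\phi_j=-\partial_jf=\pi_0\pi_j,\qquad U_j=-\log\phi_j.$$
Direct differentiation gives
$$\nabla U_j\cdot y=2\sum_k\pi_ky_k-y_j,\qquad\nabla^2U_j[y]=\sum_{k,l=0}^d\pi_k\pi_l(y_k-y_l)^2.\tag{8}$$

Fix a $d\times d$ matrix $B$, possibly singular. Put
$$F(w)=\int f(w+Bz)\,d\gamma(z),\qquad\rho_j=-\partial_jF,\qquad\rho=\sum_{j=1}^d\rho_j,$$
$$S_j=\rho_j\{-\nabla^2\log\rho_j+\nabla\log\rho_j(\nabla\log\rho_j)^\top\},\qquad S=\sum_{j=1}^dS_j.$$

**Lemma 5.** For all $x$,
$$|\nabla^2\rho_j[x]|\le S_j[x],\qquad(\nabla\rho_j\cdot x)^2\le\rho_jS_j[x],\qquad S_j[x]\le11\|x\|_\infty^2\rho_j.\tag{9}$$
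If $a$ is a random vector with $\max_k\mathbb Ee^{16|a_k|}\le2$, and $Y$ is any random variable, then for fixed $w,x$,
$$\mathbb E\{|Y|\,S_j(w+a)[x]\}\le C\|Y\|_2\,S_j(w)[x].\tag{10}$$

*Proof.* Let $\langle\cdot\rangle$ and $\operatorname{Var}$ refer to the probability measure proportional to $\phi_j(w+Bz)\,d\gamma(z)$. Derivatives of $U_j$ are evaluated at $w+Bz$. Put $\psi=\nabla U_j\cdot x$. Then
$$\nabla\log\rho_j\cdot x=-\langle\psi\rangle,\qquad-\nabla^2\log\rho_j[x]=\langle\nabla^2U_j[x]\rangle-\operatorname{Var}\psi.$$

For $g\in C_c^\infty(\mathbb R^d)$, let $\mathcal Dg=\Delta g-(z+B^\top\nabla U_j)\cdot\nabla g$, and set
$$y=x-B\nabla g,\qquad c=\|\nabla^2g\|_{\rm HS}^2+|\nabla g|^2,\qquad\alpha=\Delta g-z\cdot\nabla g.$$
These three quantities do not depend on $w$. Integration by parts and Bochner's identity give
$$\langle\psi\,\mathcal Dg\rangle=-\langle x^\top\nabla^2U_jB\nabla g\rangle,\qquad\langle(\mathcal Dg)^2\rangle=\langle c+\nabla^2U_j[B\nabla g]\rangle.$$
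Consequently
$$\langle c+\nabla^2U_j[y]\rangle=-\nabla^2\log\rho_j[x]+\operatorname{Var}(\psi+\mathcal Dg).\tag{11}$$

The functions $\mathcal Dg$ are dense in the mean-zero subspace of $L^2$. Indeed, a function $\chi\in L^2$ orthogonal to all of them is smooth and solves $\mathcal D\chi=0$, by elliptic regularity. Then $\langle|\nabla(\theta\chi)|^2\rangle=\langle\chi^2|\nabla\theta|^2\rangle$ for every cutoff $\theta$, which forces $\chi$ to be constant.

The variance in (11) can thus be made arbitrarily small. Hence $\nabla^2\log\rho_j\preceq0$, which gives the first two bounds in (9). Since $\psi+\mathcal Dg=\nabla U_j\cdot y+\alpha$ has mean $\langle\psi\rangle$, we also obtain
$$S_j(w)[x]=\inf_g\int\mathcal E(w+Bz)\,d\gamma(z),\qquad\mathcal E=\phi_j\{c+\nabla^2U_j[y]+(\nabla U_j\cdot y+\alpha)^2\}.\tag{12}$$
Taking $g=0$ and using (8) gives the third bound in (9).

To prove (10), fix $v,y,\alpha$ and $c\ge0$. Write $\pi=\pi(v)$ and $R_k=\pi_k(v+a)/\pi_k$. Jensen's inequality gives $R_k\le e^{a_k-\pi\cdot a}$, and hence $\mathbb ER_k^8\le2$. So any product of at most four of the $R_k$ has $L^2$ norm at most $2$. Moreover,
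$$\phi_j(v+a)=R_0R_j\phi_j(v),\qquad\nabla^2U_j(v+a)[y]=\sum_{k,l}\pi_k\pi_lR_kR_l(y_k-y_l)^2.$$
Since the weights $\pi_kR_k\pi_l$ sum to one,
$$\{(\nabla U_j(v+a)-\nabla U_j(v))\cdot y\}^2\le4\sum_{k,l}\pi_kR_k\pi_l(y_k-y_l)^2.$$
Cauchy–Schwarz now gives $\mathbb E\{|Y|\mathcal E(v+a)\}\le C\|Y\|_2\mathcal E(v)$. Integrate over $z$ and take the infimum in (12). ∎

**Lemma 6.** Let $x$ be a random vector with $\|x\|_\infty\le b\le1/100$, and let $\Sigma=\mathbb Exx^\top$. Let $\eta\sim N(0,\Sigma)$; if $\mathbb Ex=0$, we also allow $\eta=x$. Put $T=\operatorname{tr}(\Sigma S)$ and $N=\frac12\operatorname{tr}(\Sigma\nabla^2F)$. Then $N^2\le\rho T$, $T\le11b^2\rho$, and
$$|\mathbb EF(w+\eta)-F(w)-N(w)|+|\mathbb E\rho(w+\eta)-\rho(w)|\le CT(w).$$

*Proof.* The first two claims follow from (9), the identity $\nabla^2F[x]=-\sum_jx_j\nabla\rho_j\cdot x$, and Cauchy–Schwarz.

For fixed $x$ and $\theta\in[0,1]$, (9) and (10) give
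$$|\partial_\theta^3F(w+\theta x)|+|\partial_\theta^2\rho(w+\theta x)|\le CS(w)[x].$$
Taylor's formula proves the case $\eta=x$.

For Gaussian $\eta$, the heat equation gives
$$\mathbb EF(w+\eta)-F(w)=\int_0^1\mathbb EN(w+\sqrt t\,\eta)\,dt.$$
By (9), $|\partial_jN|\le\operatorname{tr}(\Sigma S_j)$. Integrate along the segment from $w$ to $w+\sqrt t\,\eta$, and apply (10) with $Y=\eta_j$. This gives $\mathbb E|N(w+\sqrt t\,\eta)-N(w)|\le CT(w)$. The bound for $\rho$ follows from the heat equation, $|\operatorname{tr}(\Sigma\nabla^2\rho)|\le T$, and (10) with $Y=1$. ∎

### Three bounds on the trace

Let $J=\operatorname{tr}(BB^\top S)$ and $\phi=\sum_j\phi_j$. Differentiate
$$\rho_j(w+Bv)=\int\phi_j(w+Bz)e^{v\cdot z-|v|^2/2}d\gamma(z)$$
twice at $v=0$. Since $S_j=-\nabla^2\rho_j+2\nabla\rho_j\nabla\rho_j^\top/\rho_j$, (3) gives
$$J(w)\le I(\phi(w+B\,\cdot))+4\sum_j\rho_j\log(1/\rho_j).\tag{13}$$

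We use two representations. First, for independent standard Gumbel variables $E_0,\dots,E_d$,
$$\pi_k(v)=\mathbb P(v_k+E_k\ge v_l+E_l\ \forall l).\tag{14}$$
Second, $y\mapsto f(v-y\mathbf1)$ is the distribution function of $\log\sum_{j\ge1}e^{v_j}+\vartheta$, where $\vartheta$ is standard logistic.

*Integrated bound.* If the rows of $B$ have length at most $\sqrt n$, then
$$\int J(w-y\mathbf1)\,dy\le C\ell.\tag{15}$$
Indeed, the first term in (13) integrates to zero, because $\int\phi(v-y\mathbf1)\,dy=1$. The second is at most $4\rho\log(d/\rho)$. By the Gaussian Poincaré inequality, $y\mapsto\rho(w-y\mathbf1)$ is a probability density with variance at most $n+\pi^2/3$. Its entropy is therefore at most $C\log n$.

*Pointwise bound.* For $0<\kappa\le1$,
$$J\le C\log(2d)\log(ed/\kappa)\,(\rho+\kappa).\tag{16}$$
By (14), $\phi_j(w+B\,\cdot)$ is a mixture of indicators of intersections of $2d$ halfspaces. Lemma 3 and concavity give $I(\phi_j(w+B\,\cdot))\le C\log(2d)\rho_j\log(e/\rho_j)$. Now use (13), and (4) with $\theta=\kappa/d$.

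*Equal variances.* If all rows of $B$ have length $\varsigma>0$, then
$$J(w)\le C\ell\Big\{\int\rho(w-\varsigma y\mathbf1)\,\lambda(dy)+\frac1{n\varsigma}+\frac1n\Big\}.\tag{17}$$
Apply Lemma 4 to the normalized rows of $B$, with $c_j=(E_0-E_j-w_j)/\varsigma$. By (14) and differentiation in $y$,
$$\mathbb E\varrho(y)=\varsigma\rho(w-\varsigma y\mathbf1),\qquad\mathbb E\iota(y)=\varsigma I(\phi(w-\varsigma y\mathbf1+B\,\cdot)).$$
These identities hold for every $y$. The left sides are continuous because $\varrho,\iota$ are bounded functions of $c+y\mathbf1$ and $c$ has a density. This bounds the first term in (13). For the second, use (4) with $\theta=1/(dn)$.

## 4. Proof of Theorem 2

By scaling, we may take $b$ to be a sufficiently small absolute constant.

### A martingale of quantiles

In the sampling case, let $\eta_i=x_i$ and let $\mathcal F_i$ be trivial. In the bootstrap case, let $\eta_i=\xi_ix_i$ and $\mathcal F_i=\sigma(x_1,\dots,x_i)$. In both cases $\Sigma_i=\mathbb E[\eta_i\eta_i^\top\mid\mathcal F_i]$ satisfies $\mathbb E[\Sigma_i\mid\mathcal F_{i-1}]=\Gamma$.

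Take independent $\zeta_0,\dots,\zeta_n\sim N(0,\Gamma)$, independent of everything else, and define
$$F_i(y)=\mathbb E\Big[f\Big(\mu+\sum_{k\le i}\eta_k+\zeta_0+\sum_{k>i}\zeta_k-y\mathbf1\Big)\Bigm|\mathcal F_i\Big].$$
The laws $F_n$ and $G$ can be coupled within distance
$$\Xi=\log d+\|\zeta_0\|_\infty+|\vartheta|,$$
and so can $F_0$ and $\tilde G$. The variable $\Xi$ is independent of the data, and
$$\mathbb P\{\Xi>C\log(2d/\theta)\}\le\theta\qquad(0<\theta<1).\tag{18}$$

For $\kappa\ge0$ put $\Psi_i(y)=F_i(y)+\kappa y$. Since $F_i$ is a mixture of logistic distribution functions, $\Psi_i'>0$ and $|\Psi_i''|\le\Psi_i'$. Fix a deterministic level $u_0$ in the common range of the $\Psi_i$, and let $q_i=\Psi_i^{-1}(u_0)$.

At step $i$, apply Section 3 with $BB^\top=(n-i+1)\Gamma$. For a function $\psi$ on $\mathbb R^d$, write
$$\bar\psi(y)=\mathbb E\Big[\psi\Big(\mu+\sum_{k<i}\eta_k-y\mathbf1\Big)\Bigm|\mathcal F_{i-1}\Big].$$
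Let $q$ solve $\bar F(q)+\kappa q=u_0$, and put
$$D=\bar\rho(q)+\kappa,\qquad\tau(\Sigma)=\frac{\operatorname{tr}(\Sigma\bar S(q))}{D},\qquad e(\Sigma)=\frac{\operatorname{tr}(\Sigma\,\overline{\nabla^2F}(q))}{2D}.$$
The maps $\tau$ and $e$ are linear, with $\mathcal F_{i-1}$-measurable coefficients. Write
$$\tau_i=\tau(\Gamma)=\frac{\bar J(q)}{(n-i+1)D}.\tag{19}$$

Lemma 6 and Cauchy–Schwarz give $e(\Sigma_i)^2\le\tau(\Sigma_i)\le11b^2$, and
$$\frac{\Psi_i(q)-u_0}{D}=e(\Sigma_i)+O(\tau(\Sigma_i)),\qquad\frac{\Psi_i'(q)}D=1+O(\tau(\Sigma_i)).$$
Let $\nu=(\Psi_i(q)-u_0)/\Psi_i'(q)$. For small $b$ we have $|\nu|\le1/2$. From $|\Psi_i''|\le\Psi_i'$ we get
$$\log(1+|\nu|)\le|q_i-q|\le-\log(1-|\nu|).$$
Since $q_i-q$ and $\nu$ have opposite signs, $|q_i-q+\nu|\le\nu^2$. Therefore
$$q_i-q=-e(\Sigma_i)+O(\tau(\Sigma_i)).$$
The same argument with $\zeta_i$ in place of $\eta_i$ gives $q_{i-1}-q=-e(\Gamma)+O(\tau_i)$.

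By linearity, the leading terms cancel in conditional mean. For small $b$, the increments $Y_i=q_i-q_{i-1}$ thus satisfy
$$|Y_i|\le1,\qquad|\mathbb E[Y_i\mid\mathcal F_{i-1}]|+\mathbb E[Y_i^2\mid\mathcal F_{i-1}]\le C\tau_i.$$
Hence $\mathbb E[e^{\pm Y_i}\mid\mathcal F_{i-1}]\le e^{C\tau_i}$. The $\tau_i$ are predictable, so the resulting exponential supermartingales give
$$\mathbb P\Big(|q_n-q_0|>C\sum_i\tau_i+t\Big)\le2e^{-t}.\tag{20}$$
Also $|q_n-q_0|\le n$ always. The three parts of the theorem follow from three choices of $\kappa$.

### Part (a)

Take $\kappa=0$. In (19), change variables by $u_0=\bar F(q)$ and use (15). This gives
$$\int_0^1\tau_i\,du_0\le\frac{C\ell}{n-i+1}.$$
By (20),
$$\mathbb E\int|F_n-F_0|=\int_0^1\mathbb E|q_n-q_0|\,du_0\le C\ell\log n.$$
Removing the smoothing costs at most $2\mathbb E\Xi\le C\ell$.

### Part (b)

Take $\theta=\bar u/(2n)$ and $\kappa=\theta/(n+2)$. By (16), (19) and (20), at every level,
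$$\|q_n-q_0\|_p\le C\{\log(2d)\log(dn/\bar u)\log n+p\}.$$
Choose $a=C\log(2d/\kappa)$ so that $\mathbb P(\Xi>a)\le\kappa$.

First choose the level for which $q_0=\tilde G^{-1}(u+\theta)+a$. Since $F_n(q_n)=F_0(q_0)-\kappa(q_n-q_0)$,
$$G(q_n+a)\ge F_n(q_n)-\kappa\ge u+\theta-(n+2)\kappa=u.$$
Thus $G^{-1}(u)\le q_n+a$. Choosing instead $q_0=\tilde G^{-1}(u-\theta)-a-1$ gives $G(q_n-a)<u$ in the same way, so $G^{-1}(u)\ge q_n-a$ for that level.

Finally, $\tilde M$ is a $\sqrt n$-Lipschitz function of a standard Gaussian vector. By Gaussian isoperimetry, $\tilde G^{-1}\circ\Phi$ is $\sqrt n$-Lipschitz. Since $\varphi(\Phi^{-1}(u))\ge c\bar u$,
$$|\tilde G^{-1}(u\pm\theta)-\tilde G^{-1}(u)|\le C\sqrt n\,\theta/\bar u\le C.$$
These bounds prove (b).

### Part (c)

First fix a threshold. By shifting $\mu$ and scaling coordinates down, we may assume that the threshold is $0$ and that $n\Gamma_{jj}=\underline\sigma^2$ for all $j$. We may also assume $\underline\sigma\ge8(\ell+t)$, since otherwise the claimed bound is trivial.

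Let $\Omega_0$ be the event that
$$\sum_{k\le i}(x_{kj}^2-\Gamma_{jj})\ge-\underline\sigma^2/2\quad\text{for all }i,j.$$
A sum of independent nonnegative variables $V_k$ falls $s$ below its mean with probability at most $\exp\{-s^2/(2\sum\mathbb EV_k^2)\}$. Hence $\mathbb P(\Omega_0^c)\le dn\,e^{-\underline\sigma^2/8}\le e^{-t}$.

Nazarov's inequality [12] states that a maximum of $d$ jointly Gaussian variables, with arbitrary means and standard deviations at least $\varsigma$, has density at most $(\sqrt{2\log d}+2)/\varsigma$. Take $\kappa=C\sqrt{\log(2d)}/\underline\sigma$ with $C$ large. All the hybrid sums are conditionally Gaussian. So on $\Omega_0$, by (14), every $\bar\rho$ and the densities of $F_n$, $G$ and $\tilde G$ are at most $\kappa$.

At each step, the row length of $B$ is $\varsigma\ge\underline\sigma/\sqrt n$. Also $\underline\sigma\le\sqrt n$. Thus $1/(n\varsigma)+1/n\le C\kappa$, and (17) gives
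$$\tau_i\le\frac{C\ell}{n-i+1}\quad\text{on }\Omega_0.$$

Choose the level with $q_0=0$. On $\Omega_0$,
$$|F_n(0)-F_0(0)|=|\Psi_n(0)-\Psi_n(q_n)|\le2\kappa|q_n|.$$
Use (20), and remove the smoothing by (18) with $\theta=1/n$. With probability at least $1-3e^{-t}$,
$$|G(0)-\tilde G(0)|\le C\kappa(\ell\log n+t).$$
Apply this to the original thresholds $\tilde G^{-1}(k/n)$, $1\le k<n$, with $t+\log(3n)$ in place of $t$. Monotonicity extends the bound to all thresholds at an extra cost $1/n\le C\kappa$. ∎

## 5. Proof of Theorem 1

Constants may now depend on $r$. Put $\epsilon=n^{-5r}$.

For every finite measure $\nu$ with $H\in L^2(\nu)$, the class $\mathcal H$ contains an $\epsilon\|H\|_{L^2(\nu)}$-net of at most $e^{CK}$ elements [1, Lemma A.2]. This also provides nets for the $h_k$, since $\|h_k\|_{L^2(\nu)}\le\|h\|_{L^2(\nu\otimes P^{r-k})}$. We repeatedly use
$$\Big\|\max_{j\le e^{CK}}|Y_j|\Big\|_p\le C'\max_j\|Y_j\|_L.\tag{21}$$

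### A maximal inequality

Define
$$D_k(h)=\sum_{I_{n,k}}(\delta_{X_{i_1}}-P)\cdots(\delta_{X_{i_k}}-P)h_k.$$
Define $D_k^\sharp(h)$ by replacing the first factor with $\xi_{i_1}\delta_{X_{i_1}}$.

**Lemma 7.** For $1\le k\le r$,
$$\big\|\sup_h|D_k(h)|\big\|_p+\big\|\sup_h|D_k^\sharp(h)|\big\|_p\le C(nL)^{k/2}\omega_k+Cn^{-2r}\|H\|_p.$$

*Proof.* Apply the decoupling inequality [13, Theorem 3.1.1] to the pairs $(X_i,\xi_i)$; its upper bound does not require symmetric kernels. Then symmetrize each centered coordinate. Both norms are at most a constant times
$$\Big\|\sup_h\Big|\sum_{I_{n,k}}\varepsilon^1_{i_1}\cdots\varepsilon^k_{i_k}h_k(X^1_{i_1},\dots,X^k_{i_k})\Big|\Big\|_p,$$
where the $\varepsilon_i^j$ are independent signs or standard normals.

Condition on the observations and pass to a net. By Cauchy–Schwarz, the approximation error has $L^p$ norm at most $C\epsilon n^{3r/2}\|H\|_p$. On the net, use (21) and Khintchine's inequality in each coordinate. This gives the bound $CL^{k/2}\|V\|_p$, where
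$$V=\sup_h\Big(\sum_{i_1,\dots,i_k\le n}h_k(X^1_{i_1},\dots,X^k_{i_k})^2\Big)^{1/2}.$$
Minkowski's inequality gives $\|V\|_p\le n^{k/2}\|H_k\|_p$. It remains to obtain the other term in the definition of $\omega_k$.

Consider a countable class of nonnegative functions $a$ with envelope $\bar a\in L^p(P)$. Suppose that on any $n$ points it contains a Euclidean net of radius $\epsilon(\sum_i\bar a(x_i)^2)^{1/2}$ and size $e^{CK}$. We claim that $R=\|\sup_a(\sum_ia(X_i)^2)^{1/2}\|_p$ satisfies
$$R\le C\Big\{\sqrt n\sup_a\|a\|_2+\sqrt L\,\big\|\max_i\sup_aa(X_i)\big\|_p+\epsilon\sqrt n\|\bar a\|_p\Big\}.\tag{22}$$
To see this, symmetrize $\sum_ia(X_i)^2$ in $L^{p/2}$ and pass to the net. Using (21), $\sum a^4\le\max a^2\sum a^2$ and Cauchy–Schwarz, we get
$$R^2\le n\sup_a\|a\|_2^2+CR\Big\{\sqrt L\,\big\|\max_i\sup_aa(X_i)\big\|_p+\epsilon\sqrt n\|\bar a\|_p\Big\}.$$
This implies (22).

For $0\le s\le k$ and $E\subset\{1,\dots,s\}$, let
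$$V_{s,E}=\max_{(i_j)_{j\in E}}\sup_h\|h_k\|_{L^2(\nu_1\otimes\cdots\otimes\nu_k)},\qquad
\nu_j=\begin{cases}\delta_{X^j_{i_j}},&j\in E,\\ nP,&j\le s,\ j\notin E,\\ \sum_i\delta_{X_i^j},&j>s.\end{cases}$$
For $s<k$, condition on all samples except the $(s+1)$th. Apply (22) to the functions $a(x)$ obtained by putting $\nu_{s+1}=\delta_x$ in this norm, indexed by $h$ and $(i_j)_{j\in E}$. For $\bar a^2$, take the corresponding integral of $P^{r-k}H^2$, summed over $(i_j)_{j\in E}$. The required nets exist by the triangle inequality and a union over at most $n^k$ tuples. We obtain
$$\|V_{s,E}\|_p\le C\{\|V_{s+1,E}\|_p+\sqrt L\|V_{s+1,E\cup\{s+1\}}\|_p+\epsilon n^{k/2}\|H\|_p\}.$$
Finally, $V_{0,\emptyset}=V$ and $\|V_{k,E}\|_p=n^{(k-|E|)/2}m_{k,|E|}$. Iterating and using $L\le n$ proves the lemma. ∎

### Reduction to Theorem 2

Write $m=m_{1,1}$. We construct maxima as in Theorem 2, with $\log d\le CK$ and $b=4m/\sqrt n$, such that
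$$\|Z-M\|_p+\|Z^\sharp-M^\sharp\|_p+\|\tilde Z-\tilde M\|_p\le C\Delta_p.\tag{23}$$

*Linearization.* The Hoeffding decomposition gives
$$\frac{\mathbb U_n(h)}r=\frac{D_1(h)}{\sqrt n}+\sum_{k=2}^r\binom rk\frac{\sqrt n\,D_k(h)}{r|I_{n,k}|},$$
$$\mathbb U_n^\sharp(h)=\frac1{\sqrt n}\sum_i\xi_i\{h_1(X_i)-Ph_1\}+\sum_{k=2}^r\binom{r-1}{k-1}\frac{\sqrt n\,D_k^\sharp(h)}{|I_{n,k}|}-\bar\xi\,\mathbb U_n(h),$$
where $\bar\xi=n^{-1}\sum_i\xi_i$. By Lemma 7, the suprema of the sums over $k\ge2$ have $L^p$ norm at most $C\Delta_p$. Since $\omega_1\le2m$, the last term contributes at most $C\sqrt{p/n}\,(\sqrt L\,m+\Delta_p)\le C\Delta_p$.

*Discretization.* Take an $\epsilon\|H\|_2$-net $h^1,\dots,h^d$ in $L^2(P^r)$ and a corresponding partition of $\mathcal H$ into nonempty cells. Let $\mu_j$ be the supremum of $\mu$ on cell $j$.

The differences between each $h$ and its net point form a VC type class with envelope $2H$ and entropy parameter at most $CK$. For this class, $m_{1,0}\le\epsilon\|H\|_2$ and $m_{1,1}\le2m$. Lemma 7 with $k=1$ bounds the discretization error of both linear processes by $C\Delta_p$. Centering the multiplier process adds at most $C\sqrt p\,\epsilon\|H\|_2$. For $W_P$, Dudley's entropy bound and Gaussian concentration give an error at most $C\sqrt L\,\epsilon\|H\|_2$.

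*Truncation.* Put $s=s_{1,1}$, $g_j=h_1^j1\{s\le2m\}$ and
$$x_{ij}=n^{-1/2}\{g_j(X_i)-Pg_j\},\qquad Y_i=s(X_i)1\{s(X_i)>2m\}.$$
Take $\tilde M=\max_j\{\mu_j+W_P(g_j)\}$.

Markov's inequality gives $\mathbb P(\max_iY_i>0)\le1/4$. By independence, $n\mathbb P(Y_1>t)\le2\mathbb P(\max_iY_i>t)$ for all $t\ge0$. Hence $n\mathbb EY_1\le2m$ and $n\mathbb EY_1^2\le2m^2$.

For independent nonnegative variables and $a\ge1$, the Hoffmann-Jørgensen–Talagrand inequality [14, Chapter 6] gives
$$\Big\|\sum_iV_i\Big\|_a\le Ca\Big(\sum_i\mathbb EV_i+\big\|\max_iV_i\big\|_a\Big).$$
Thus $\|\sum_iY_i\|_p\le Cpm$ and $\|(\sum_iY_i^2)^{1/2}\|_p\le C\sqrt p\,m$.

The centered discarded part of each $h_1^j(X_i)$ is at most $Y_i+\mathbb EY_1$ in absolute value. So truncation changes the sampling maximum by at most $Cpm/\sqrt n$ in $L^p$. By (21), it changes the bootstrap maximum by at most $C\sqrt{Lp}\,m/\sqrt n$, and the Gaussian maximum by at most $C\sqrt L\,m/\sqrt n$. This proves (23). Truncation also changes each standard deviation by at most $\sqrt2\,m/\sqrt n$.

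### Conclusion

*(a) and (b).* On the real line, the quantile coupling attains the Wasserstein distance $W_a$ for every $a\ge1$, and
$$W_a^a(G,\tilde G)=\int_0^1|G^{-1}-\tilde G^{-1}|^a\,du.$$
Apply the triangle inequality for $W_a$, conditionally on $X$ in the bootstrap case. Part (a) follows from (23) and Theorem 2(a). Part (b) follows from (23), Theorem 2(b) and $\|\log(1/\bar u)\|_{L^p(du)}\le Cp$.

*(c).* We may assume that $\beta^{-1/p}\delta_p$ is small. Then the $g_j$ have standard deviation at least $\underline\sigma/2$, so $\tilde M$ has density at most $\kappa=C\sqrt K/\underline\sigma$. For any random variables $Y,Y'$ and any $t>0$,
$$d_K(Y,\tilde M)\le d_K(Y',\tilde M)+\kappa t+t^{-p}\|Y-Y'\|_p^p.$$
Balancing the last two terms gives
$$d_K(Y,\tilde M)\le d_K(Y',\tilde M)+2(\kappa\|Y-Y'\|_p)^{p/(p+1)}.\tag{24}$$

By (23) and Markov's inequality, the conditional $L^p$ norm of $Z^\sharp-M^\sharp$ is at most $C\beta^{-1/p}\Delta_p$ with probability at least $1-\beta/2$. Since $\log(1/\beta)\le p\beta^{-1/p}$, Theorem 2(c) gives
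$$d_K(\mathcal L(M^\sharp\mid X),\tilde M)\le C\beta^{-1/p}\delta_p$$
with probability at least $1-\beta/2$. By (2), $d_K(M,\tilde M)\le C\delta_p$. Now apply (24) to the three pairs in (23), conditionally on $X$ for the bootstrap pair.

*(d).* Take $\beta=e^{-p}$. Since $m\ge\underline\sigma$, we have $\delta_p\ge n^{-1/2}$, and so $\delta_p^{-1/(p+1)}\le C$. This proves the first claim.

The proof of (c) gives the same bounds with the continuous law of $\tilde M$ as target. So with probability at least $1-1/n$, the value $c_\alpha^\sharp$ lies between the $(\alpha\pm C\delta_p)$-quantiles of $\tilde M$. Together with $d_K(Z,\tilde M)\le C\delta_p$, this proves the second claim. ∎

## 6. Sharpness and an application

### Lower bounds

Take $r=2$, $n\ge3$ and $\mu=0$. Every coupling has mean error at least $|\mathbb EZ^\sharp-\mathbb E\tilde Z|$.

**The first term of $\Delta_2$ is sharp up to $\log^2n$, jointly in $n$, the envelope and the entropy.** Let $P$ be uniform on $[0,1]$. Take $h(x,y)=b1_E(x)+b1_E(y)$, where $E$ ranges over unions of at most $k\le n$ rational intervals of total length at most $\epsilon$. Then
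$$\mathbb U_n^\sharp(h)=\frac{n-2}{n-1}\,\frac b{\sqrt n}\sum_i(\xi_i-\bar\xi)1_E(X_i).$$
The sets $E$ can pick out any subset of $\{X_1,\dots,X_k\}$ from the sample, so $\mathbb EZ^\sharp\ge cbk/\sqrt n$. By continuity of the Brownian bridge, $\mathbb E\tilde Z\to0$ as $\epsilon\to0$. Here we may take $K\asymp k\log n$, and then $\Delta_2\le Cbk\,n^{-1/2}\log^2n$ whenever $K+2\le n$.

**The term $m_{2,0}/\sqrt n$ is necessary.** Let $X_i=(\varepsilon_i,\varepsilon_i')$ consist of independent signs. Take the two kernels $h_\pm=\varepsilon_1'+\varepsilon_2'\pm\sigma\varepsilon_1\varepsilon_2$, with $\sigma\ge1$. Then $m_{1,1}=1$, $m_{2,0}\asymp\sigma$ and $\mathbb E\tilde Z=0$. With $T=\sum_i\varepsilon_i$,
$$\mathbb E[Z^\sharp\mid X]=\sigma\sqrt{2/\pi}\,\frac{|T|}{n-1}\sqrt{1-T^2/n^2}.$$
Hence $\mathbb EZ^\sharp\ge c\sigma/\sqrt n$.

**No data-based method has Kolmogorov error of smaller order than $m_{1,1}/(\underline\sigma\sqrt n)$.** Let $h(x,y)=x+y$ on $\{0,\pm b\}$, with $2\le b^2\le n$. Let $P_\theta$ give mass $\theta/(2b^2)$ to each of $\pm b$, for $\theta\in\{1,1+b/(2\sqrt n)\}$. The $\chi^2$ divergence of the second law from the first is at most $1/(2n)$. So the two sample laws are within $1/2$ in total variation. The two targets $N(0,\theta)$ are at Kolmogorov distance at least $cb/\sqrt n$. Under one of the two laws, any estimator therefore errs by at least $cb/(2\sqrt n)$ with probability at least $1/4$.

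### Local $U$-processes

Let $X_i=(T_i,V_i)$ with $T_i\in\mathbb R^D$, and let $\mu=0$. Consider a countable class of kernels
$$h=c_h^{-1}b^{D/2-Dr}\psi(v_1,\dots,v_r)\prod_{j=1}^r\mathsf k\Big(\frac{t-t_j}b\Big),$$
indexed by a location $t$, a symmetric function $\psi$ and a bandwidth $b\in[\underline b,\bar b]$. Assume the following, uniformly in $n$.

* The functions $\mathsf k,\psi$ and the numbers $1/c_h>0$ are bounded, and $\mathsf k$ is supported in $[-1,1]^D$.
* The density of $T_i$ is bounded on all windows $t+[-b,b]^D$.
* The variances $\operatorname{Var}_P(h_1)$ are bounded below.
* $K=O(\log n)$ for a constant envelope of order $\underline b^{D/2-Dr}$.

These conditions hold in the setting of [1, Theorem 4.4]. That theorem also requires
$$n\underline b^{3D/2}\gtrsim n^c(\bar b/\underline b)^{D(r-2)},\qquad\bar b/\underline b\lesssim\underline b^{-1/(2r)},$$
and gives an unspecified polynomial rate.

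**Corollary 8.** Let $\hat c_h$ be estimators with $\sup_h|\hat c_h/c_h-1|\le\varepsilon\le1/2$ with probability at least $1-\varepsilon$. Compute $Z$ and $Z^\sharp$ with $\hat c_h$ in place of $c_h$. Then
$$\sup_\alpha|\mathbb P(Z\le c_\alpha^\sharp)-\alpha|\le C\Big\{\frac{\log^{5/2}n}{\sqrt{n\underline b^D}}+\varepsilon\log n\Big\},$$
where $C$ depends only on $r$, $D$ and the constants in the assumptions.

Thus the bandwidth requirement becomes $n\underline b^D\gg\log^5n$, with no restriction on $\bar b/\underline b$.

*Proof.* Put $N=n\underline b^D$. We may assume that $n$ is large and $N\ge\log^5n$. Take $p=2\log n$, so that $L\asymp\log n$.

We have $|h_k|\le Cb^{D/2-Dk}\prod_{j\le k}1\{\|t_j-t\|_\infty\le b\}$. Hence $m_{k,l}\le C\underline b^{-D(k+l-1)/2}$, and
$$\sqrt n\,(L/n)^{(k+l)/2}m_{k,l}\le C\sqrt L\,(L/N)^{(k+l-1)/2}.$$
Also $n^{-r}\|H\|_\infty\le CN^{-1/2}$. Thus $\Delta_p\le CN^{-1/2}\log^2n$, and Theorem 1(d) proves the case $\hat c_h=c_h$.

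Since $m_{1,0}+\omega_1\le C$, Lemma 7 and the linearization step show that $\sup_h|\mathbb U_n(h)|$ and $\sup_h|\mathbb U_n^\sharp(h)|$ have $L^p$ norm at most $C\sqrt{\log n}$. On the event where the estimators are accurate, replacing $c_h$ by $\hat c_h$ therefore adds at most $C\varepsilon\sqrt{\log n}$ to (23). Repeating the proof of Theorem 1(c) and (d) with this addition gives the result. ∎

## References

1. X. Chen and K. Kato. Jackknife multiplier bootstrap: finite sample approximations to the $U$-process supremum with applications. *Probab. Theory Related Fields* 176 (2020). arXiv:1708.02705.
2. V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50 (2022).
3. V. Chernozhukov, D. Chetverikov and Y. Koike. Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Ann. Appl. Probab.* 33 (2023).
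4. Z. Gao and W. Zhang. Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.
5. M. E. Lopes and R. Masini. High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
6. V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
7. V. Chernozhukov and D. Chetverikov. High-dimensional moderate deviations and Gaussian bootstrap over rectangles. arXiv:2612.11551.
8. K. Ball, F. Barthe and A. Naor. Entropy jumps in the presence of a spectral gap. *Duke Math. J.* 119 (2003).
9. E. Giné, R. Latała and J. Zinn. Exponential and moment inequalities for $U$-statistics. In *High Dimensional Probability II*, 2000.
10. S. Imai and Y. Koike. Gaussian approximation for high-dimensional $U$-statistics with size-dependent kernels. arXiv:2504.10866.
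11. A. De, S. Nadimpalli and R. A. Servedio. Gaussian approximation of convex sets by intersections of halfspaces. arXiv:2311.08575.
12. V. Chernozhukov, D. Chetverikov and K. Kato. Detailed proof of Nazarov's inequality. arXiv:1711.10696.
13. V. de la Peña and E. Giné. *Decoupling: From Dependence to Independence*. Springer, 1999.
14. M. Ledoux and M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.
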